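\documentclass[12pt,reqno]{amsart}
\usepackage[letterpaper,margin=0.9in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,mathtools,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Further question}
\newcommand{\C}{\mathbb C}
\newcommand{\dd}{\partial}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fw}{\mathfrak w}
\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathcal M}
\newcommand{\F}{\mathcal F}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Cend}{\operatorname{Cend}}
\newcommand{\Mat}{\operatorname{Mat}}
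\newcommand{\Span}{\operatorname{span}}
\newcommand{\wrd}[1]{\langle #1\rangle}

\title[Conformal superalgebras of polynomial growth]{Simple Lie conformal superalgebras of polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 17B65, 17B69; Secondary 17B66, 17B68}
\keywords{Lie conformal superalgebra, Virasoro element, polynomial growth, Cartan type, free fields}

\begin{document}
\begin{abstract}
We prove that a simple Lie conformal superalgebra with a Virasoro element
and polynomial growth is of one of two kinds. Either its annihilation
algebra is, modulo the center, a primitive algebra of formal vector
fields, or it consists of bilinear expressions in finitely many free
fields, as $W_{1+\infty}$ does. The number of generating fields may be
infinite, and no finite representation or associative envelope is
assumed. If the algebra has a nondegenerate central term, then it is
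finite or of the second kind. Thus free fields account for all simple
linear $W$-algebras of polynomial growth that have infinitely many
generators and nondegenerate two-point functions.
\end{abstract}
\maketitle
{\footnotesize\tableofcontents}

\section{Introduction}\label{sec:intro}
The Kac--van de Leur conjecture \cite{KvdL} lists the simple Lie
superalgebras obtained by adding finitely many fields to the Virasoro
algebra. Chen, Liu and Yang \cite{CLY} proved it by a reduction to the
classification of finite simple Lie conformal superalgebras
\cite{DK,FK}. Many natural extensions of the Virasoro algebra need
infinitely many fields; the best known is $W_{1+\infty}$ \cite{PRS}.
Classifying the infinite simple Lie conformal superalgebras under a growth
restriction is a long-standing problem \cite{Kac97,Xu,BKL}. It is the
conformal counterpart of the problem solved by Mathieu for graded Lie
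algebras \cite{Mathieu}. We treat it for algebras with a Virasoro element,
and show that all examples come from vector fields or from free fields.

The ground field is $\C$, and ideals and modules are graded by parity. Let
$R$ be a Lie conformal superalgebra, with bracket
$[a_\lambda b]=\sum_j\lambda^ja_{(j)}b/j!$.

\begin{definition}
An even element $L\in R$ is a \emph{Virasoro element} if
$[L_\lambda L]=(\dd+2\lambda)L$, $L_{(0)}=\dd$, and $L_{(1)}$ is
diagonalizable with real eigenvalues and eigenspaces $R_\Delta$ such that
every $R_{\le w}=\bigoplus_{\Delta\le w}R_\Delta$ is finite-dimensional.
We write $\wt a=\Delta$ for $a\in R_\Delta$. The algebra has
\emph{polynomial growth} if $\dim R_{\le w}=O(w^d)$ for some $d$.
\end{definition}

Finite algebras have $d=1$. A bounded number of generators in each unit
interval of weights, usually called linear growth, gives $d=2$.

The \emph{annihilation algebra} of $R$ is
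$\fa=R[t]/(\dd+\dd_t)R[t]$. It is spanned by symbols $a(f)$, with
$a\in R$ and $f\in\C[t]$, and
\begin{equation}\label{eq:ann}
 (\dd a)(f)=-a(f'),\qquad
 [a(f),b(g)]=\sum_{j\ge0}\frac1{j!}(a_{(j)}b)(f^{(j)}g).
\end{equation}

Let $M$ be a free $\C[\dd]$-supermodule of finite rank. A \emph{conformal
endomorphism} of $M$ is a linear map $F\colon\C[t]\to\End_\C M$ such that
$[\dd,F(f)]=-F(f')$ and, for each $m\in M$, $F(t^n)m=0$ for $n\gg0$.
These maps form an associative conformal superalgebra $\Cend M$, with
\[
 (\dd F)(f)=-F(f'),\qquad
 (G_{(n)}F)(f)=\sum_j(-1)^j\binom nj G(t^{n-j})F(t^jf).
\]
An \emph{anti-involution} of a subalgebra is an even $\C[\dd]$-linear
involution $\sigma$ such that
$\sigma(G_\lambda F)=\pm\sigma(F)_{-\lambda-\dd}\,\sigma(G)$, with the
Koszul sign.

\begin{definition}\label{def:types}
A simple algebra $R$ is of \emph{Cartan type} if $\fa$ has a proper
subalgebra of finite codimension. It is of \emph{free-field type} if it is
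isomorphic to
\[
 J\qquad\text{or}\qquad\{F\in J:\sigma F=-F\},
\]
with the commutator bracket, for data of the following form:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $M$ is a free $\C[\dd]$-supermodule of finite rank, and $\mathcal E$
is $\Cend M$ or the supercommutant in $\Cend M$ of an odd automorphism
of $M$;
\item $J$ is a left ideal of $\mathcal E$ containing an element $F$ with
$F(1)$ injective;
\item $\sigma$ is an anti-involution of $J$.
\end{enumerate}
\end{definition}

As a vector space, $\Cend M$ is the tensor product of $M$ and its
conformal dual. Its elements are the bilinears
$\dd^i\psi\,\dd^j\bar\psi$ in finitely many free fields, which explains the
name. The algebra $W_{1+\infty}$ is the central extension of $\Cend M$ for
$M$ of rank one.

\begin{theorem}\label{thm:main}
Let $R$ be a simple Lie conformal superalgebra with a Virasoro element and
polynomial growth. Then $R$ is of Cartan type or of free-field type. In
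the first case, $\fa/Z(\fa)$ is simple and is dense in a primitive
linearly compact Lie superalgebra.
\end{theorem}

For the primitive linearly compact Lie superalgebras see \cite{Kac98}. In
the purely even case the conclusion takes a classical form.

\begin{corollary}\label{cor:even}
Let $R$ be as in Theorem~\ref{thm:main} and purely even. Then one of the
following holds:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\fa/Z(\fa)$ is a dense subalgebra of one of Cartan's simple Lie
algebras of formal vector fields $W_n$, $S_n$, $H_n$, $K_n$;
\item $R$ is $\Cend_{N,P}=\Mat_N(\C[\dd,x])P(x)$, where $\det P\ne0$, with
the commutator bracket, or the algebra of skew elements of $\Cend_{N,P}$
under an anti-involution.
\end{enumerate}
\end{corollary}

The algebras in (ii) form the series $gc_{N,P}$, $oc_{N,P}$, $spc_{N,P}$
of Boyallian, Kac and Liberati \cite{BKL}. They have linear growth, as do
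all algebras of free-field type. Hence faster polynomial growth forces
Cartan type. Every degree of growth occurs there: take
$\fa=\operatorname{Der}\C[t,q_1,\ldots,q_{n-1}]$ and
$L(f)=-f\dd_t+f'\sum_iq_i\dd_{q_i}$.

In conformal field theory one also requires nondegenerate two-point
functions. A \emph{central term} on $R$ is a $2$-cocycle $\omega$ with
$\omega_\lambda(a,b)\in\C\lambda^{\wt a+\wt b-1}$. It is
\emph{nondegenerate} if $\omega_\lambda(R,b)=0$ implies $b=0$.

\begin{theorem}\label{thm:central}
Let $R$ be as in Theorem~\ref{thm:main}. If $R$ has a nondegenerate
central term, then $R$ is finite over $\C[\dd]$ or of free-field type.
\end{theorem}

The finite algebras are listed in \cite{FK}. Theorem~\ref{thm:central} is
an algebraic, two-dimensional relative of the principle that higher spin
symmetry forces free fields \cite{MZ}. Both theorems are exhaustion
statements. We do not list the possible Virasoro elements within each
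family, and in the Cartan case we identify $\fa/Z(\fa)$ only up to
completion.

The closest earlier results start from a representation or an associative
structure. Boyallian, Kac and Liberati \cite{BKL} studied irreducible
subalgebras of $gc_N$. De Sole and Kac \cite{DSK} classified those
normalized by the $\mathfrak{sl}_2$-part of a Virasoro element. Kolesnikov
\cite{Kolesnikov} classified the finitely generated simple associative
conformal algebras of linear growth. Xu \cite{Xu} constructed simple
conformal superalgebras of finite growth from matrix algebras. Su and Yue
\cite{SY} found simple algebras of linear growth that embed in no $gc_N$.
In Theorem~\ref{thm:main}, the finite module and the associative product
are conclusions.

Two borrowed ideas enter the proof. The operators $\T_2^m$ of
Section~\ref{sec:words} are the differentiators of Billig and Futorny
\cite{BF}. Their analogues with more points are related to the ideals
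studied by Iyudu and Sierra \cite{IS}. The last step of
Section~\ref{sec:assoc} follows the pattern of Herstein's Lie theory of
simple rings \cite{Herstein}.

\paragraph{Outline of the proof.}
Consider products $L(z_1)\cdots L(z_s)$ of Virasoro fields at distinct
points. Section~\ref{sec:growth} uses a dimension count to show that, for
some $s$, these products annihilate $R_{\le w}$ once the coincidences
$z_i=z_j$ are suppressed to order $o(w)$. This is the only use of
polynomial growth.

There are then two cases. If two points suffice for every vector of the
graded dual of $R$, we call $R$ local. Section~\ref{sec:local} shows that
a local algebra has a finite-dimensional coadjoint orbit, and so is of
Cartan type. If $R$ is not local, Section~\ref{sec:nonlocal} separates the
points and keeps the action at one of them. This produces a
representation in which $R$ is closed under symmetrized left and right
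multiplications. Section~\ref{sec:assoc} deduces from this that the
representation can be taken finite and that $R$ is of free-field type.
Section~\ref{sec:final} completes the proofs.

\section{Words in the annihilation algebra}\label{sec:words}
\subsection{Notation}
Throughout, $R$ is simple with Virasoro element $L$, and $\Delta_0$ is its
least weight. Elements of $R$ are called fields. Formulas are written for
even elements, and Koszul signs are understood in general.

Put $U=U(\fa)$ and $\fw=\{L(f):f\in\C[t]\}$, so that
$[L(f),L(g)]=L(f'g-fg')$. The algebra $\fa$ acts on $R$ by
$a(t^n)=a_{(n)}$. This module is simple, since $L(1)=\dd$. The element
$a(t^n)$ changes weights in $R$ by $\wt a-n-1$. It changes weights in the
graded dual $R^*=\bigoplus_\Delta R_\Delta^*$ by the opposite amount. In
particular,
\begin{equation}\label{eq:order}
 a_{(j)}b=0\qquad(j\ge\wt a+\wt b-\Delta_0).
\end{equation}

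For fields $a_1,\ldots,a_s$ and $P\in\C[z_1,\ldots,z_s]$, define the
\emph{word} $\wrd{a_1,\ldots,a_s;P}\in U$ by linearity from
\[
 \wrd{a_1,\ldots,a_s;f_1(z_1)\cdots f_s(z_s)}=a_1(f_1)\cdots a_s(f_s).
\]
When fields are permuted, they carry their variables with them. If
adjacent fields $a,b$ have variables $z,z'$, then \eqref{eq:ann} gives the
\emph{commutation rule}
\begin{equation}\label{eq:comm}
 \wrd{\ldots,a,b,\ldots;P}-\wrd{\ldots,b,a,\ldots;P}
 =\sum_j\frac1{j!}\wrd{\ldots,a_{(j)}b,\ldots;\dd_z^jP|_{z=z'}}.
\end{equation}
Thus $a$ and $b$ commute if $P$ is divisible by a high enough power of
$z-z'$. For two copies of $L$, the square suffices.

For $s\ge2$, set
\[
 V_s=\prod_{i<j}(z_i-z_j),\qquad
 \Theta_s(P)=\wrd{L,\ldots,L;P},\qquad
 \T_s^m=\Theta_s(V_s^m\C[z_1,\ldots,z_s]).
\]
If $V_s^2$ divides $P$, then $\Theta_s(P)$ depends only on the
symmetrization of $P$. Moreover,
\begin{equation}\label{eq:adaction}
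 [L(f),\Theta_s(P)]=\Theta_s(f\cdot P),\qquad
 f\cdot P=\sum_i\bigl(f'(z_i)-f(z_i)\dd_i\bigr)P.
\end{equation}
The vector field $\sum_if(z_i)\dd_i$ preserves the ideal $(V_s)$. Hence
$\T_s^m$ is stable under $\ad\fw$.

\subsection{Two identities}
For two sets of variables $z_i,z_i'$, $1\le i\le s$, put
\[
 D_s=\prod_{i<j}(z_i-z_j)(z_i-z_j')(z_i'-z_j)(z_i'-z_j').
\]
This polynomial is invariant under each interchange
$z_i\leftrightarrow z_i'$, and it restricts to $V_s^4$ at $z'=z$.

\begin{lemma}\label{lem:idem}
For $m\ge2$, the space $\T_s^{4m}$ lies in the span $\T_s^m\T_s^m$ of
products.
\end{lemma}
\begin{proof}
Given $Q$, let $P=D_s^m\,Q\bigl((z+z')/2\bigr)\prod_i(z_i-z_i')$. With the
variables in the order $z_1,\ldots,z_s,z_1',\ldots,z_s'$, the word
$\Theta_{2s}(P)$ lies in $\T_s^m\T_s^m$. The factor $D_s^m$ allows us to
reorder the variables as $z_1,z_1',z_2,z_2',\ldots$. Since $P$ is
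antisymmetric in each pair, each pair may be replaced by half its
commutator. The result is $\Theta_s(V_s^{4m}Q)$.
\end{proof}

\begin{lemma}\label{lem:replace}
Fix $s\ge2$, and let $L^{s-1}$ denote $s-1$ copies of $L$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For each $a\in R$ there are an integer $c$ and a finite-dimensional
subspace $B\subset U$ such that
$\wrd{a,L^{s-1};V_s^{m+c}P}\in B\,\T_s^m\,B$ for all $m$ and $P$.
\item If $a$ is homogeneous of nonzero weight and $N\ge\wt a+2-\Delta_0$
is an integer, then
$\wrd{a,L^{s-1};V_s^{m+3N}P}\in\sum_i[a(t^i),\T_s^m]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $a,b\in R$, and suppose that $b_{(j)}a=b_{(j)}L=0$ for $j\ge N$. For
$j<N$, the Chinese remainder theorem gives a polynomial
$G=\sum_{i<sN}G_it^i$, with $G_i\in V_s^{-2N}\C[z]$, such that
\[
 G\equiv(t-z_1)^j \bmod (t-z_1)^N,\qquad
 G\equiv0 \bmod (t-z_l)^N\quad(l\ge2).
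\]
By \eqref{eq:comm},
\begin{equation}\label{eq:replace}
 \wrd{b_{(j)}a,L^{s-1};V_s^{m+2N}P}
 =\sum_{i<sN}\bigl[b(t^i),\wrd{a,L^{s-1};G_iV_s^{m+2N}P}\bigr].
\end{equation}
Applying $\dd$ to the first field of a word amounts to applying $-\dd_1$
to its polynomial, which costs one power of $V_s$. Therefore the fields
with property (a) form an ideal. It contains $L$, so it is $R$.

For (b), skew-symmetry gives
$(\wt a)a=L_{(1)}a=\sum_{i<N}(-\dd)^i(a_{(1+i)}L)/i!$. Apply
\eqref{eq:replace} to the products $a_{(1+i)}L$.
\end{proof}

\subsection{The center}
For $u\in U$, write $u^{[j]}=(-\ad L(1))^ju/j!$. Thus
$a(g)^{[j]}=a(g^{(j)})/j!$. For $x\in\fa$ and $b\in R$, Taylor's formula
turns \eqref{eq:ann} into
\begin{equation}\label{eq:taylor}
 [x,b(f)]=\sum_j(x^{[j]}b)(t^jf),\qquad
 (xb)(f)=\sum_j\bigl[x^{[j]},b((-t)^jf)\bigr].
\end{equation}

\begin{lemma}\label{lem:center}
The Lie superalgebra $\fa/Z(\fa)$ is simple and infinite-dimensional.
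\end{lemma}
\begin{proof}
Let $I$ be a proper ideal. The fields $a$ with $a(f)\in I$ for all $f$
form a proper ideal of $R$, which is zero. The second formula in
\eqref{eq:taylor} now shows that $I$ acts trivially on $R$. The first
shows that $I$ is central. Finally, $\fw$ meets the center trivially.
\end{proof}

\section{Polynomial growth and approximate identities}\label{sec:growth}
For $s\ge2$, define the nondecreasing function
\[
 g_s(w)=\min\{m\ge0:\T_s^mR_{\le w}=0\}.
\]
If $P$ is homogeneous, then $\Theta_s(P)$ changes weights in $R$ by
$s-\deg P$. Hence $g_s(w)\le w+O(1)$.

\begin{proposition}\label{prop:approx}
If $R$ has polynomial growth, then $g_r(w)=O(w^{1/2})$ for some $r\ge3$.
\end{proposition}
\begin{proof}
Let $\dim R_{\le w}=O(w^d)$, and fix $r\ge\max(3,4d)$. Put $V=V_r$ and
\[
 A(w)=\{P:\Theta_r(P)R_{\le w}=0\}.
\]
The space $\Hom(R_{\le w},R_{\le w+r})$ has dimension $O(w^{2d})$. The
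dimension of the space of symmetric polynomials of degree at most $e$
grows like $e^r$. Hence $A(w)$ contains a nonzero symmetric polynomial
$P$, divisible by $V^2$, of degree $O(w^{1/2})$.

An element of $\fw$ raises weights by at most one. By
\eqref{eq:adaction}, it therefore maps $A(w)$ into $A(w-1)$. We use this
first to multiply $P$ and then to differentiate it.

On polynomials in one variable, with the action $f\cdot p=f'p-fp'$, a
direct calculation shows that $\Theta_2((z-z')^2h(z,z'))$ acts as
multiplication by $-4h(t,t)$. For a symmetric polynomial
$h(z_1,\ldots,z_r)$, let
\[
 u=\Theta_{2r}\Bigl(D_r^{2r+1}\,h(z)\prod_i(z_i-z_i')^2\Bigr),
\]
with the variables in the order $z_1,z_1',z_2,z_2',\ldots$. The polynomial
$u\cdot P$ is a sum over the ways of assigning the $2r$ operators to the
$r$ variables of $P$. Each term involves at most $2r$ differentiations.
Because of the factor $D_r^{2r+1}$, it vanishes if operators from
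different pairs are assigned to the same variable. In the remaining terms
each pair acts on a variable of its own. Thus
\[
 u\cdot P=(-4)^r\,r!\,V^{8r+4}hP\in A(w-2r).
\]
Put $Q=V^{8r+4}P$. Since $\Theta_r(Qh)$ depends only on the
symmetrization of $h$, the whole ideal generated by $Q$ lies in $A(w-2r)$.

Let $I(w)$ be the largest ideal of $\C[z]$ contained in $A(w)$. By the
Leibniz rule, the vector fields $\sum_iz_i^j\dd_i$ map $I(w)$ into
$I(w-1)$. By Cramer's rule, so does each $V\dd_i$. Induction gives
\[
 V^{|\alpha|}\dd^\alpha Q\in I(w-2r-|\alpha|).
\]
Choose $\alpha$ with $|\alpha|=\deg Q$ such that $\dd^\alpha Q$ is a
nonzero constant. Then $g_r(w-2r-\deg Q)\le\deg Q=O(w^{1/2})$, and the
proposition follows.
\end{proof}

\begin{definition}
A vector in an $\fa$-module is \emph{local} if it is annihilated by
$\T_2^m$ for some $m$. The algebra $R$ is \emph{local} if every vector of
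$R^*$ is local.
\end{definition}

\section{The local case}\label{sec:local}
In this section $\widehat R$ denotes either $R$ or the central extension
$R\oplus\C\mathbf1$ defined by a central term, with $\wt\mathbf1=0$ and
$\dd\mathbf1=0$. In both cases $\fa$ acts on $\widehat R$. We assume that
every vector of the graded dual $\widehat R^*$ is local. No growth
assumption is needed here.

Lemma~\ref{lem:replace} gives a two-point identity for each field. The
main point is to bound its order by the weight of the field plus a
constant.

\begin{lemma}\label{lem:slope}
For each $\xi\in\widehat R^*$ there is $C$ such that
\[
 \wrd{a,L;(t-z')^nP(t,z')}\xi=\wrd{L,a;(t-z')^nP(t,z')}\xi=0
\]
for all homogeneous $a\in R$, all $P$, and all $n\ge\wt a+C$. Here $t$ is
the variable of $a$.
\end{lemma}
\begin{proof}
The vectors $a(1)\xi$ and $a(t)\xi$, for $a\in R$, have weights bounded
above. Together with $\xi$ they span a finite-dimensional space, which is
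annihilated by some $\T_2^m$. Choose $C\ge\max(m,2,2-\Delta_0)$. By
\eqref{eq:order}, the two words in the statement are then equal. By
Lemma~\ref{lem:replace}(a), we can enlarge $C$ so that the assertion holds
for the finite-dimensional space of fields of weight less than $2$.

We use induction on $\Delta=\wt a\ge2$. For fixed $a$, consider
homogeneous polynomials of a fixed total degree, and use descending
induction on $n$. Put $s=(z+z')/2$. For a monomial $h$, define
\[
 G(t;z,z')=G_0+tG_1=
 \begin{cases}
 (z-z')^{n+1}h(s),&n\text{ odd},\\
 (z-z')^n(t-s)h(s),&n\text{ even}.
 \end{cases}
\]
The polynomials $G_0,G_1$ are symmetric in $z,z'$ and divisible by
$(z-z')^m$. By the choice of $m$, the operator
\[
 [\Theta_2(G_0),a(1)]+[\Theta_2(G_1),a(t)]
\]
annihilates $\xi$. Expand it by \eqref{eq:comm}, and put
$F_j=\dd_z^jG|_{z=t}$. This polynomial is divisible by $(t-z')^{n+1-j}$,
while $L_{(j)}a$ has weight $\Delta+1-j$. So $L_{(j)}a$ commutes with $L$
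in a word with polynomial $F_j$. By the symmetry of $G$, the two copies of
$L$ make equal contributions, and
\[
 \sum_j\frac1{j!}\wrd{L_{(j)}a,L;F_j}\xi=0.
\]
The terms with $j\ge2$ vanish by induction on the weight. The terms with
$j=0,1$ add up to $\wrd{a,L;F}\xi$, where
\[
 F=\bigl((\Delta-1)\dd_z-\dd_t\bigr)G\big|_{z=t}
 \equiv\gamma\,(t-z')^nh\Bigl(\frac{t+z'}2\Bigr)\pmod{(t-z')^{n+1}}.
\]
Here $\gamma=(\Delta-1)(n+1)$ for odd $n$, and
$\gamma=(\Delta-1)(n-1)/2-1$ for even $n$. Since $\Delta\ge2$ and $n\ge4$,
we have $\gamma\ne0$. This completes the descending induction.
\end{proof}

\begin{lemma}\label{lem:orthogonal}
Let $\xi\in\widehat R^*$ be homogeneous, with $\xi\circ\dd=0$. Then
$\xi(\fa\,b)=0$ for every homogeneous $b\in\fa L$ of sufficiently large
weight.
\end{lemma}
\begin{proof}
We may assume that $b=a'_{(j)}L$ with $a'$ homogeneous. Skew-symmetry and
the rule $a_{(n)}\dd=\dd a_{(n)}+na_{(n-1)}$ give
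\[
 \xi(a_{(n)}a'_{(j)}L)
 =\pm\sum_i(-1)^i\binom ni\xi(a_{(n-i)}L_{(j+i)}a')
 =\pm\xi\bigl(\wrd{a,L;(t-z')^nz'^{\,j}}a'\bigr).
\]
For homogeneous $a$, the left side vanishes unless
$n=\wt a+\wt b-1-\wt\xi$. If $\wt b$ is large, then this $n$ is at least
$\wt a+C$, and the right side vanishes by Lemma~\ref{lem:slope}.
\end{proof}

\begin{proposition}\label{prop:local}
If $R$ is local, then it is of Cartan type. If it also has a nondegenerate
central term, then it is finite.
\end{proposition}
\begin{proof}
Since $L_{(0)}\ne0$, we have $L\notin\dd R$. Choose an even
$\xi\in R_2^*$ with $\xi(L)=1$ and $\xi\circ\dd=0$. Define
$\varphi\in\fa^*$ by $\varphi(x)=\xi(xL)$. By
Lemma~\ref{lem:orthogonal}, the value $\xi(xx'L)$ depends on $x'$ only
through the projection of $x'L$ to a fixed finite-dimensional space
$R_{\le w}$. Hence the bilinear form $\varphi([x,x'])$ has finite rank. It
is nonzero, since $[L(t^2),L(1)]=2L(t)$ and $\varphi(L(t))=2$. Its radical
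is the stabilizer of $\varphi$, which is therefore a proper subalgebra of
finite codimension.

Now let $\widehat R=R\oplus\C\mathbf1$ be defined by a nondegenerate
central term $\omega$, and let $\varepsilon\in\widehat R^*$ be the
coefficient of $\mathbf1$. We have $\fw\varepsilon\subset R^*$. Since
$\fw$ is a finitely generated Lie algebra, the $\fw$-module generated by
$\fw\varepsilon$ is finitely generated. As $\T_2^m$ is stable under
$\ad\fw$, this module is annihilated by $\T_2^m$ for some $m\ge2$. It
contains $\T_2^m\varepsilon$, so $\T_2^{4m}\varepsilon=0$ by
Lemma~\ref{lem:idem}. Thus every vector of $\widehat R^*$ is local.

Apply Lemma~\ref{lem:orthogonal} to $\varepsilon$. For every $a$ of large
weight we get $\omega_\lambda(R,a_{(1)}L)=0$, so $a_{(1)}L=0$. But
$a_{(1)}L\equiv(\wt a)a$ modulo $\dd R$. Hence $R_\Delta\subset\dd R$ for
large $\Delta$, and $R$ is finite.
\end{proof}

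\section{The nonlocal case}\label{sec:nonlocal}
In this section $R$ has polynomial growth and is not local.

\subsection{Failure of locality at every order}
\begin{lemma}\label{lem:witness}
There is a weight $\Delta_1$ with the following property. For every large
integer $k$ there are a homogeneous $Z\in R_{\le10k}$ and a homogeneous
symmetric polynomial $Q$, divisible by $V_2^k$, such that
\[
 0\ne\Theta_2(Q)Z\in R_{\Delta_1}.
\]
In particular, $g_2(10k)>k$.
\end{lemma}
\begin{proof}
Let $\xi\in R^*$ be a homogeneous nonlocal vector of least weight
$\Delta_1$. Take $k$ so large that $\T_2^k$ annihilates all vectors of
smaller weight. Choose a homogeneous $P$ of least degree such that
$\eta=\Theta_2(V_2^kP)\xi\ne0$. For large $k$, the weight of $\eta$ is
positive. We claim that $\deg P\le8k$.

Put $E=U(\fw)\xi$, $E_1=\T_2^kE$, and $E_2=\T_2^{4k}E$. These are
$\fw$-modules, and $E_1$ is generated by $\T_2^k\xi$. The latter space is
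stable under $L(1)$, since $\T_2^kL(1)\xi=0$. The operators $L(t^j)$ with
$j\ge1$ do not lower weights in $R^*$. Hence all weights of $E_1$ are at
least $\wt\eta$. By Lemma~\ref{lem:idem}, $E_2\subset\T_2^kE_1$, so all
weights of $E_2$ exceed $\wt\eta$.

Suppose that $\deg P>8k$. In
\[
 L(t)\eta=\Theta_3\bigl(z_0(z_1-z_2)^kP(z_1,z_2)\bigr)\xi,
\]
expand $P=\sum_{i,j}p_{ij}(z_0)(z_1-z_0)^i(z_2-z_0)^j$. The terms with
$i\ge4k$ lie in $E_2$. So do those with $j\ge4k$, because the last two
fields commute. The remaining terms are sums of vectors
$L(f)\Theta_2(V_2^kP')\xi$ with $\deg P'<8k$, and they vanish by
minimality. Thus $L(t)\eta=-(\wt\eta)\eta$ lies in $E_2$, a contradiction.

It follows that $\wt\eta\le10k$ for large $k$. Take for $Q$ the
symmetrization of $V_2^kP$, and choose a homogeneous $Z$ with
$\eta(Z)\ne0$.
\end{proof}

By Proposition~\ref{prop:approx} and Lemma~\ref{lem:witness}, there is $n$
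with $2\le n<r$ such that the ratio $g_n(w)/(1+g_{n+1}(2w))$ is unbounded.
Otherwise we would have $g_2(w)=O(1+g_r(2^rw))=o(w)$. We can therefore
choose sequences of integers $w_i,m_i,k_i$ with
\begin{equation}\label{eq:scales}
 m_i=2+g_{n+1}(2w_i),\qquad m_i/k_i\to0,\qquad k_i/g_n(w_i)\to0.
\end{equation}
Then $k_i\to\infty$ and $k_i/w_i\to0$.

Fix a nonprincipal ultrafilter on the set of indices $i$. For the rest of
this section, integers, polynomials, fields and vectors are sequences
indexed by $i$. An assertion about them means that it holds for almost all
$i$, and we omit the index. The constants in $O(k)$ do not depend on $i$.
Constant sequences are called \emph{standard}. The sequences of complex
numbers form an algebraically closed field $K$. A field $a$ is
\emph{admissible} if $a\in R_{\le c}$ with $c=O(k)$. All words below have
standard length and admissible fields. Their polynomials are unrestricted.

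\subsection{The action at one point}
Let $y=(y_1,\ldots,y_n)$ be new variables, and put
\[
 v=V_n(y),\qquad\chi(z)=\prod_j(z-y_j).
\]
Let $\Psi$ be the space of sequences of linear maps
$\psi\colon\C[y]\to R_{\le w+c}$, where $c=O(k)$. All their values lie in
$R_{\le2w}$. Polynomials in $y$ act by $(h\psi)(p)=\psi(hp)$, and $\fa$
acts on the values. These actions commute, so a word with a polynomial
$P(y,z)$ acts on $\Psi$.

Call $\psi$ \emph{smooth} if for every $c_0=O(k)$ there is $c=O(k)$ such
that
\[
 \wrd{a;v^c\chi(z)^cP(y,z)}\psi=0
 \qquad\text{for all }a\in R_{\le c_0}\text{ and all }P.
\]
Let $S$ be the space of smooth vectors, modulo the vectors annihilated by
$v^c$ for some $c=O(k)$. Multiplication by $v^c$ is surjective on $\Psi$,
because a linear map on the ideal $(v^c)$ extends to $\C[y]$. Also $\psi$
is smooth if $v^c\psi$ is. Hence $v^c$ is invertible on $S$ for $c=O(k)$.
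We use the following two facts.

\begin{enumerate}[label=\textup{(S\arabic*)}]
\item Given a smooth $\psi$ and fields $a_1,\ldots,a_s$, there is
$c=O(k)$ such that $\wrd{a_1,\ldots,a_s;P}\psi=0$ whenever $P$ is
divisible by $v^c\chi(z_l)^c$ for some $l$. Indeed, move $a_l$ to the
right by \eqref{eq:comm}. By \eqref{eq:order}, the extra terms are shorter
words in admissible fields, in which the power of $\chi$ has dropped by
$O(k)$. The same argument shows that words preserve smoothness. So words
act on $S$, even with denominators $v^{O(k)}$.
\item When a word is expanded into monomials, the number of terms may
depend on the index $i$. If such a sum of vectors is nonzero in $S$, then
so is some sequence of its terms: at each index, choose a term that needs
the highest power of $v$ to annihilate it. Thus a vanishing statement for
all sequences of terms implies the same statement for their sums.
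\end{enumerate}

For $c=O(k)$, choose $e_j\in v^{-2c}\C[y,z]$ with
$e_j\equiv\delta_{jl}$ modulo $(z-y_l)^c$ for all $l$. For $\psi\in S$,
define
\[
 \wrd{a_1,\ldots,a_s;P}^{(j)}\psi
 =\wrd{a_1,\ldots,a_s;P\,e_j(z_1)\cdots e_j(z_s)}\psi,
\]
with $c$ large enough. By (S1), the result does not depend on $c$. Modulo
high powers of $\chi$, the $e_j$ are orthogonal idempotents with sum $1$
and with vanishing derivatives. Therefore, for fixed $j$, these operators
multiply by concatenation and satisfy \eqref{eq:ann} and
\eqref{eq:comm}. Operators with different superscripts commute.

Let $S_0$ consist of the vectors annihilated by all products
$L(f_2)^{(2)}\cdots L(f_n)^{(n)}$. Put $\M=S/S_0$. For a word $u$, let
$\rho(u)$ be the operator on $\M$ induced by $u^{(1)}$. In particular,
$\rho$ gives a representation of $\fa_K=K\otimes\fa$.

\begin{lemma}\label{lem:onepoint}
We have $\rho(\T_2^m)=0$ and $\rho(L(1))\ne0$.
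\end{lemma}
\begin{proof}
For $\psi\in S$, the vector
$L(f_2)^{(2)}\cdots L(f_n)^{(n)}\,\Theta_2((z-z')^mP)^{(1)}\psi$ equals
$\Theta_{n+1}(F)\psi$, where
\[
 F=(z-z')^mP\,e_1(z)e_1(z')\prod_{j\ge2}f_j(z_j)e_j(z_j).
\]
By (S1), the factor in front of the idempotents matters only modulo high
powers of $z-y_1$, $z'-y_1$, and the $z_j-y_j$. Modulo these powers, every
difference of two of the variables $z,z',z_2,\ldots,z_n$, other than
$z-z'$, has an inverse with denominator $v^{O(k)}$. So we may replace $F$
by a multiple of $V_{n+1}^m$. Since $\T_{n+1}^mR_{\le2w}=0$, this proves
the first assertion.

For the second, let $c_1=\lfloor(g_n(w)-1)/4\rfloor$, so that
$c_1/k\to\infty$. By Lemma~\ref{lem:idem}, there is $Y\in R_{\le w}$ with
$\T_n^{c_1}\T_n^{c_1}Y\ne0$. Define $\psi(h)=\Theta_n(h)Y$. We have
\[
 \bigl(\wrd{a;v^c\chi^cP}\psi\bigr)(h)=\pm\wrd{a,L^n;V_{n+1}^cPh}Y .
\]
For admissible $a$, this vanishes for a suitable $c=O(k)$. Indeed, use
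$\T_{n+1}^mR_{\le2w}=0$, with Lemma~\ref{lem:replace}(b) for the
components of $a$ of nonzero weight and Lemma~\ref{lem:replace}(a) for the
finite-dimensional space $R_0$. Thus $\psi$ is smooth.

By the choice of $Y$, some vector $\Theta_n(V_n(z)^{c_1}P)\psi$ is not
annihilated by $v^{c_1}$. It is therefore nonzero in $S$. Insert
$\sum_je_j(z_l)$ for every $l$, and expand. A term in which two variables
$z_l,z_{l'}$ receive the same $e_j$ vanishes by (S1), because
\[
 (z_l-z_{l'})^{2c}\in\bigl((z_l-y_j)^c,(z_{l'}-y_j)^c\bigr).
\]
By (S2), some vector $L(f_1)^{(1)}\cdots L(f_n)^{(n)}\psi$ is nonzero.
Hence $\rho(L(f_1))\ne0$. Since $L(f_1)$ is the commutator of an element
$L(f)$ with $L(1)$, we conclude that $\rho(L(1))\ne0$.
\end{proof}

\subsection{Left and right multiplications}
The algebra $R_K=K\otimes R$ is simple. Indeed, $R$ is a simple
$\fa$-module with finite-dimensional weight spaces, so its even
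endomorphisms are scalars. Let $U_K=K\otimes U$.

For any nontrivial representation $\rho$ of $\fa_K$ on a space $\M$, put
$\F=\Hom_K(K[t],\End\M)$. For $x\in\fa_K$ and $F\in\F$, define
\begin{equation}\label{eq:lr}
 (l_xF)(f)=\sum_j\rho(x^{[j]})F((-t)^jf),\qquad
 (r_xF)(f)=-\sum_jF((-t)^jf)\rho(x^{[j]}).
\end{equation}
The map $x\mapsto\sum_j(-t)^jx^{[j]}$ is a homomorphism
$\fa_K\to\fa_K[t]$. Hence $l$ and $r$ are commuting representations, and
the first formula in \eqref{eq:lr} holds for all $x\in U_K$. So $\F$ is a
module over $U_K\otimes U_K$. Let $U^+$ and $U^-$ be the spaces of
symmetric and antisymmetric tensors in $U_K\otimes U_K$.

Send $a\in R_K$ to the map $f\mapsto\rho(a(f))$. The kernel is a proper
ideal, so this embeds $R_K$ in $\F$. By \eqref{eq:taylor}, the action of
$x$ on $R_K$ becomes $l_x+r_x$.

\begin{proposition}\label{prop:symmetric}
For the representation of Lemma~\ref{lem:onepoint}, the subspace
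$R_K\subset\F$ is stable under $U^+$.
\end{proposition}
\begin{proof}
Apply Lemma~\ref{lem:witness} to each $k_i$. This gives an admissible
field $Z$ and a nonzero element $X=\Theta_2(Q)Z\in K\otimes R_{\Delta_1}$.
It suffices to prove that $U^+X\subset R_K$. Indeed, $U^+$ is an algebra
containing all $l_x+r_x$, and these operators generate $R_K$ from $X$.

Consider a word in standard fields with polynomial $\Xi$, and apply it to
$Z$. Iterating the second formula in \eqref{eq:taylor} expresses the image
of the result in $\F$ as a sum of terms. In each term, every field of the
word is placed to the left or to the right of $Z$, as in \eqref{eq:lr}.
The polynomial is $\Xi$ with all variables shifted by the variable of $Z$.
This shift does not affect differences of variables.

For a fixed list of standard fields there is $c=m+O(1)$ with the following
property.
\begin{itemize}
\item[$(*)$] A term vanishes if a copy of $L$ with variable $z$ and
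another field with variable $x$ are placed on the same side, and
$(x-z)^c$ divides $\Xi$.
\end{itemize}
For adjacent fields this follows from Lemmas~\ref{lem:onepoint} and
\ref{lem:replace}(a), together with (S2). In general, move the other field
toward $L$ by \eqref{eq:comm}, and use induction on the length.

Since $k/m\to\infty$, property $(*)$ applies to $X$ itself. Only the two
terms with one $L$ on each side of $Z$ survive. They are equal, because
$Q(z,z')$ is symmetric. Hence each of them is $X/2$.

Now let $u=\wrd{a_1,\ldots,a_p;P(x)}$ and
$u'=\wrd{b_1,\ldots,b_q;P'(x')}$ be standard words with homogeneous fields
and polynomials. Such words span $U$. Take $c$ as in $(*)$ for these
fields and $L$. Let $e(x)\in(z-z')^{-2c}\C[x,z,z']$ be homogeneous of
degree zero, with
\[
 e\equiv1 \bmod (x-z)^c,\qquad e\equiv0 \bmod (x-z')^c.
\]
Put
\[
 \Xi=P(x)P'(x')Q(z,z')\prod_\alpha e(x_\alpha)
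      \prod_\beta\bigl(1-e(x'_\beta)\bigr).
\]
Since $c=o(k)$, the factor $Q$ clears all denominators, and $\Xi$ is a
polynomial divisible by $(z-z')^c$. The element
\[
 X'=\wrd{a_1,\ldots,a_p,b_1,\ldots,b_q,L,L;\Xi}Z
\]
has standard weight, so it belongs to $R_K$.

In the expansion of $X'$, the two final copies of $L$ must be on opposite
sides, by $(*)$. Again by $(*)$, we may replace $e$ by $1$ at each
variable on the side of $z$, and by $0$ at each variable on the side of
$z'$. Thus all $a_\alpha$ lie on the side of $z$, and all $b_\beta$ lie on
the side of $z'$. Two terms remain, and
\[
 X'=\tfrac12(l_ur_{u'}+r_ul_{u'})X.
\]
These operators span $U^+$.
\end{proof}

\section{The associative envelope}\label{sec:assoc}
We now leave the sequences behind and work over the field $K$.

\begin{proposition}\label{prop:assoc}
Suppose that $\fa_K$ has a nontrivial representation $\rho$ for which
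$R_K\subset\F$ is stable under $U^+$. Then $R_K$ is of free-field type.
\end{proposition}
\begin{proof}
Put $J^-=U^-R_K$ and $J=R_K+J^-=(U_K\otimes U_K)R_K$. Since
$U^-U^-\subset U^+$, we have $U^-J^-\subset R_K$.

\emph{Step 1: two gradings.} Let $H=l_{L(t)}$ and $H'=r_{L(t)}$. The
operator $H+H'$ is diagonalizable on $J$ and gives the weight on $R_K$.
Let $J_\Delta$ be its eigenspaces. As $H-H'\in U^-$,
\[
 (H-H')J_\Delta\subset(R_K)_\Delta+(H-H')(R_K)_\Delta.
\]
So $H-H'$ has finite rank on $J_\Delta$, and it vanishes there if
$\Delta<\Delta_0$. Consequently $J$ is the direct sum of the joint
generalized eigenspaces $J_{h,h'}$ of $H$ and $H'$. For $h\ne h'$, the
space $J_{h,h'}$ is finite-dimensional, and it is zero if
$h+h'<\Delta_0$.

\emph{Step 2: a simple module.} Suppose that $J_{h,h'}=0$ for all $h\ne0$.
Since $l_{L(1)}$ shifts $h$ by one, it vanishes on $J$. Then $l$ vanishes
on all of $\fw$. Applying this to $L\in J$ gives
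$\rho(L(f))\rho(L(g))=0$ for all $f,g$. Since $\fw$ is perfect,
$\rho(\fw)=0$, which contradicts the embedding of $R_K$ in $\F$.

So we can choose a nonzero $F\in J_{h,h'}$ of definite parity with
$h\ne0$. Let $M$ be a simple quotient of the module generated by $F$ under
$l$. It is nontrivial. It is the sum of the generalized eigenspaces
$M_\mu$ of $L(t)$, and $M_\mu$ is a subquotient of $J_{\mu,h'}$. By
Step~1, every vector of $M$ is annihilated by $a(t^n)$ for $n\gg0$. Thus
$M$ is a conformal module, with $\dd=L(1)$.

If $\dd m=0$, then $a(t^{n+1})m=0$ implies $a(t^n)m=0$. So $\fa_Km=0$,
and $m=0$. Therefore $\dd$ embeds $M_\mu$ in $M_{\mu+1}$. It follows that
every $M_\mu$ is finite-dimensional, including $M_{h'}$, and that $M$ is
torsion-free over $K[\dd]$.

If $u\in U_K$ and $\rho(u)=0$, then $\rho(u^{[j]})=0$ for all $j$, so
$l_u=0$. Hence the action on $M$ factors through $\rho(U_K)$. The
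resulting homomorphism $\rho(U_K)\to\End M$ is compatible with $l$, $r$,
and the embeddings of $R_K$. We may therefore replace $\M$ by $M$. The
hypothesis and Step~1 remain valid, and $J$ now consists of conformal
endomorphisms of $M$.

\emph{Step 3: the module is finite.} For a conformal endomorphism $F$ and
$m\in M$, put
\[
 \pi_{m,n}(F)=\sum_j\frac{(-\dd)^j}{j!}F(t^{n+j})m .
\]
These vectors determine $F$, since
\begin{equation}\label{eq:invert}
 F(t^n)m=\sum_j\frac{\dd^j}{j!}\pi_{m,n+j}(F).
\end{equation}
For every conformal endomorphism $G$, we have
$e^{-z\dd}G(g(t-z))=G(g)e^{-z\dd}$ as formal series in $z$. This identity
and the relation $[\dd,F(f)]=-F(f')$ give
\begin{equation}\label{eq:pi}
\begin{gathered}
 \pi_{m,n}(G_{(j)}F)=G(t^j)\,\pi_{m,n}(F),\qquad
 \pi_{m,n}(l_uF)=u\,\pi_{m,n}(F),\\
 \pi_{\dd m,n}(F)=n\,\pi_{m,n-1}(F).
\end{gathered}
\end{equation}
In particular, $\pi_{m,n}$ maps $J_{h,h'}$ into $M_h$. By
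\eqref{eq:invert}, an element $F\in J_{h,h'}$ has all values $F(f)m$ in
$K[\dd]M_h$.

The Virasoro element is a finite sum of such elements, and $L(1)=\dd$.
Hence $\dd M$ lies in a finitely generated $K[\dd]$-module. Since $\dd$ is
injective, $M$ is finitely generated, and thus free of finite rank.

\emph{Step 4: $J$ is a left ideal.} By Schur's lemma, the supercommutant
of $\fa_K$ on $M$ is $K$ or $K\oplus K\theta$, with $\theta$ an odd
automorphism. Let $\mathcal E$ be its supercommutant in $\Cend M$. Then
$J\subset\mathcal E$, and $J$ is stable under $\dd=l_{L(1)}+r_{L(1)}$.

Let $F\in J$, $G\in\mathcal E$, and $j\ge0$. By the last formula in
\eqref{eq:pi} and the finiteness of $M$, the vectors $\pi_{m,n}(F)$ span a
finite-dimensional space. By the density theorem, $G(t^j)$ agrees on this
space with some $u\in U_K$. Then \eqref{eq:invert} and \eqref{eq:pi} give
$G_{(j)}F=l_uF\in J$. So $J$ is a left ideal of $\mathcal E$. It contains
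$L$, and $L(1)$ is injective.

\emph{Step 5: identification of $R_K$.} The intersection $R_K\cap J^-$ is
an ideal of $R_K$. If it equals $R_K$, then
$J^-\subset U^-J^-\subset R_K$, and $R_K=J$.

Otherwise $J=R_K\oplus J^-$. Let $\sigma$ be $-1$ on $R_K$ and $+1$ on
$J^-$. It commutes with $U^+$ and anticommutes with $U^-$. Hence it is
$K[\dd]$-linear, and $\sigma l_x=r_x\sigma$ for $x\in\fa_K$. For
$a\in R_K$ and $F\in J$, this says that
\[
 \sigma(a_\lambda F)=-\sigma(F)_{-\lambda-\dd}\,a
 =\sigma(F)_{-\lambda-\dd}\,\sigma(a).
\]
As $R_K$ generates the associative conformal superalgebra $J$,
associativity extends this identity to all pairs of elements of $J$. Thus
$\sigma$ is an anti-involution, and $R_K$ is its algebra of skew elements.
\end{proof}

\section{Completion of the proofs}\label{sec:final}
\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:central}]
Suppose first that $R$ is not local. By Propositions~\ref{prop:symmetric}
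and \ref{prop:assoc}, $R_K$ is of free-field type. The algebra $R$ has
countable dimension, so it is defined over a countable subfield
$K_0\subset\C$. Both $K$ and $\C$ are algebraically closed and have the
cardinality of the continuum. They are therefore isomorphic over $K_0$.
Such an isomorphism carries $R_K$ to $R$, so $R$ is of free-field type.

If $R$ is local, then Proposition~\ref{prop:local} shows that it is of
Cartan type, and that it is finite in the presence of a nondegenerate
central term. This proves Theorem~\ref{thm:central} and the first
assertion of Theorem~\ref{thm:main}.

Finally, let $R$ be of Cartan type. Choose a maximal subalgebra $\fa_0$ of
finite codimension. It contains $Z(\fa)$; otherwise
$\fa=\fa_0+Z(\fa)$, which is impossible because $\fa$ is perfect. Define
$\fa_{j+1}=\{x\in\fa_j:[x,\fa]\subset\fa_j\}$. These subalgebras have
finite codimension. Their intersection is an ideal, so it is $Z(\fa)$ by
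Lemma~\ref{lem:center}. The completion $\varprojlim\fa/\fa_j$ is linearly
compact. The closure of $\fa_0$ is a maximal open subalgebra containing no
nonzero ideal. Thus the completion is primitive, and the simple algebra
$\fa/Z(\fa)$ is dense in it.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:even}]
By Cartan's theorem \cite{Guillemin}, an infinite-dimensional primitive
linearly compact Lie algebra is $W_n$, $S_n$, $H_n$, $K_n$, or an
extension of $S_n$ or $H_n$ by one outer derivation. The extensions have
no dense perfect subalgebra. This gives (i) in the Cartan case.

In the free-field case, the simple module $M$ of
Proposition~\ref{prop:assoc} has a single parity. Hence
$\mathcal E=\Cend_N=\Mat_N\C[\dd,x]$. Every left ideal of this algebra has
the form $\Cend_{N,P}$ for a matrix $P(x)$ \cite{BKL}. Since $J$ contains
an element $F$ with $F(1)$ injective, $\det P\ne0$.
\end{proof}

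\subsection{Further questions}
\begin{question}[Faster growth]
The proof uses polynomial growth only to obtain $g_r(w)=o(w)$ for some
$r$. Does Theorem~\ref{thm:main} hold whenever
$\log\dim R_{\le w}=o(\sqrt w)$?
\end{question}

\begin{question}[Explicit models of Cartan type]
Which homomorphisms from $\fw$ to a primitive linearly compact Lie
superalgebra come from a Virasoro element, and does such a homomorphism
determine $R$?
\end{question}

\begin{question}[Algebras without a Virasoro element]
Can the Virasoro element be replaced by an action of $\fw$ by outer
derivations? In the nonlocal case, innerness is what makes the module $M$
finite, so one should expect infinitely many free fields.
\end{question}

\end{document}
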